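\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{observation}[lemma]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\E}{\mathbb E}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\T}{\mathcal T}
\newcommand{\crec}{c_{\rm rec}}
\newcommand{\eps}{\epsilon}
\newcommand{\s}{\sigma}

\title{A complexity barrier at the clustering threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that clustering in random constraint satisfaction problems obstructs \emph{all} polynomial-time algorithms for the following task. An adversary adds a few constraints to a random instance, and we must output an assignment close in Hamming distance to a random solution of the result. The permitted error is far larger than the number of added constraints.

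For $r$-XORSAT with $n^\gamma$ added constraints, the complexity changes inside the clustering window. At density $c_r^*-n^{-\delta}$, error $n^{\gamma+O(\delta)}$ can be achieved in linear time. At density $c_r^*+n^{-\delta}$, error $n^{1-O(\delta)}$ cannot be achieved in polynomial time unless $\mathrm{NP}=\mathrm{RP}$.

For graph and hypergraph colouring, NAE-SAT, and symmetric models with soft constraints, we prove hardness throughout the part of the replica symmetric phase above the tree reconstruction threshold, which is the predicted location of clustering. There is a $\rho>0$ such that, for every $\eps>0$, error $\rho n$ cannot be achieved against $\eps n$ added constraints unless the polynomial hierarchy collapses.
\end{abstract}

\section{Introduction}

As the density of a random constraint satisfaction problem (CSP) grows, its solutions break into many distant clusters. For $r$-XORSAT, this happens when a 2-core appears~\cite{am,ikkm}, and Gao and Molloy~\cite{gm} described the clusters inside the window where they are born. For other models, clustering is predicted to begin at the reconstruction threshold of an associated random tree~\cite{mm,pnas}. For colourings, it has been established at that location to first order in the number of colours~\cite{aco}, and above the freezing threshold~\cite{molloy}, which is strictly larger when there are many colours~\cite{sz}.

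Much of the interest in clustering comes from the belief that it causes computational hardness. The rigorous support for this belief concerns restricted classes of algorithms: local algorithms~\cite{gs}, low-degree polynomials~\cite{bh,hs}, and samplers whose output varies continuously with the input~\cite{ams}. Some restriction is unavoidable. Gaussian elimination solves $r$-XORSAT whether or not it is clustered, and see~\cite{dqi} for a quantum sampler in a clustered phase. Gao and Molloy end their paper by asking what difficulty clustering does create, whether it starts with the 2-core, and what this says about other CSPs.

We give an answer that places no restriction on the algorithm. Instead, we ask it to tolerate a few adversarial constraints. These constraints may encode a hard problem, so we only ask for an approximate answer. The algorithm may get every variable touched by the adversary wrong, and vastly more besides.

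For $r$-XORSAT below the clustering threshold, it can simply ignore the adversary. We show that above the threshold no efficient strategy works, under standard worst-case assumptions. We then prove the same for sampling in a wide family of other models, starting exactly at the reconstruction threshold. The reason is that the clusters form an error-correcting code. A rough approximation to a solution identifies its cluster, and the cluster remembers how the adversary's constraints were satisfied.

Codes have been used before to show that NP witnesses are hard to approximate~\cite{ks,fln}, and random graphs serve as gadgets in Sly's proof of hardness at the uniqueness threshold~\cite{sly2}. In those reductions the whole instance is designed. Here almost all of it is random, and the work lies in showing that the random part corrects errors, even at densities where no variable is frozen.

\section{Main results}

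We first define the models, the thresholds and the computational task. A property holds a.a.s.\ if its probability tends to 1 as $n\to\infty$.

\subsection{Random linear equations and other random CSPs}

For $r\ge3$, the system $X_r(n,cn)$ has $\lfloor cn\rfloor$ equations in $n$ variables over GF(2). Each equation has $r$ uniformly chosen variables and a uniform right-hand side. We write $c_r^*$ for the threshold for a non-empty 2-core, and $c_r^{\rm sat}$ for the satisfiability threshold.

A general \emph{model} is a probability distribution $p$ on a finite set of functions $\psi:[q]^r\to[0,\infty)$, where $q,r\ge2$. For vectors $x_1,\dots,x_r\in\mathbb R^q$, put $\psi[x_1,\dots,x_r]=\sum_{s\in[q]^r}\psi(s)\prod_jx_j(s_j)$. We assume:
\begin{enumerate}
\item[(S1)] each $\psi$ has average 1 when any one argument is fixed;
\item[(S2)] $p$ is invariant under permutations of $[q]$;
\item[(S3)] $\Psi(x):=\sum_\psi p(\psi)\psi[x,\dots,x]\le1$ for every probability vector $x$.
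\end{enumerate}
The random instance $G=G(n,c)$ has $n$ variables and $\mathrm{Po}(cn)$ independent constraints. Each constraint $a$ has a uniform $r$-tuple of variables and a function $\psi_a$ drawn from $p$. In our theorems we condition on the hypergraph being simple. This event has probability $\Theta(1)$, so we can ignore it when proving that something is unlikely. Put
\[
w_G(\s)=\prod_a\psi_a(\s),\qquad Z=\sum_{\s\in[q]^n}w_G(\s),\qquad \mu_G=w_G/Z .
\]

The model is \emph{soft} if every $\psi$ is positive. Examples are the Potts antiferromagnet and the diluted $r$-spin glass. We call a model \emph{admissible} if it is soft, or it is proper $q$-colouring of $r$-uniform hypergraphs with $(q,r)\ne(2,2)$, or it is $r$-NAE-SAT with $r\ge3$. In the last two cases $\mu_G$ is uniform on the solutions.

\subsection{Clustering}

The tree $T=T_c$, with an assignment $\s$, is generated as follows. The root $o$ is a variable with a uniform value. Each variable has $\mathrm{Po}(rc)$ child constraints. Each of these draws $\psi$ from $p$, places its parent in a uniform position, and has $r-1$ child variables, whose values are drawn with probability proportional to $\psi$. We call the law of $(T,\s)$ the \emph{broadcast law}.

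Let $b_v$ be the law of $\s_v$ given $T$ and the tail $\sigma$-field of the assignment. \emph{Reconstruction} holds if $b_o$ is non-uniform with positive probability. This property is monotone in $c$, and its threshold is $\crec$.

We say that $c$ is in the \emph{replica symmetric phase} if a.a.s.\ $Z\ge q^ne^{-o(n)}$ and two independent samples from $\mu_G$ agree on $(1/q+o(1))n$ variables. For colourings, NAE-SAT, and the soft models of~\cite{soft}, both properties hold at every density below the condensation threshold~\cite{soft,ckm}. For graph colouring with large $q$, reconstruction and condensation occur at average degrees $(1+o(1))q\log q$ and $(2+o(1))q\log q$ respectively~\cite{sly1,ckm}.

\subsection{Robust algorithms}

\begin{definition}
An \emph{$N$-modification} $G^+$ of $G$ is a satisfiable instance obtained by adding at most $N$ variables and at most $N$ hard constraints, each an arbitrary condition on at most four variables.

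Consider a randomised algorithm that is given $G$ and $G^+$ and outputs $X\in[q]^n$. It is an \emph{$(N,R)$-robust sampler} if, for all large $n$, the following holds with probability at least $1/2$ over $G$. For every $N$-modification $G^+$, we can couple $X$ with $\s\sim\mu_{G^+}$ so that, with probability at least $2/3$, they differ on at most $R$ of the original variables.

It is an \emph{$(N,R)$-robust solver} if the same holds when $\s$ may be any solution of $G^+$.
\end{definition}

Every robust sampler is a robust solver.

\subsection{Our contribution}

For linear equations, the complexity of both tasks changes inside the clustering window.

\begin{theorem}\label{txor}
Fix $r\ge3$. There is a constant $K$ such that, for all sufficiently small constants $\gamma,\delta>0$, the following hold for $X_r(n,cn)$.
\begin{enumerate}
\item[(a)] If $c=c_r^*-n^{-\delta}$, or $c$ is a constant below $c_r^*$, then there is a linear-time $(n^\gamma,n^{\gamma+K\delta})$-robust sampler.
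\item[(b)] If $c=c_r^*+n^{-\delta}$, or $c$ is a constant in $(c_r^*,c_r^{\rm sat})$, then there is no polynomial-time $(n^\gamma,n^{1-K\delta})$-robust solver unless $\mathrm{NP}=\mathrm{RP}$.
\end{enumerate}
\end{theorem}

Our main theorem extends the lower bound to models with no linear structure.

\begin{theorem}\label{tmain}
Fix an admissible model and a density $c>\crec$ in the replica symmetric phase. There is a $\rho>0$ such that, for every $\eps>0$, there is no polynomial-time $(\eps n,\rho n)$-robust sampler for $G(n,c)$ unless $\mathrm{coNP}\subseteq\mathrm{NP/poly}$.
\end{theorem}

\noindent\textbf{Remarks.}

\noindent(i) The inclusion $\mathrm{coNP}\subseteq\mathrm{NP/poly}$ would collapse the polynomial hierarchy~\cite{yap}.

\noindent(ii) The content of Theorem~\ref{tmain} is that $\rho$ does not depend on $\eps$. Theorem~\ref{txor}(a) shows that an adversary alone cannot force such a conclusion.

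\noindent(iii) No parameter is assumed to be large. For graph colouring, Theorem~\ref{tmain} holds even if $G^+$ must itself be a graph colouring instance.

\noindent(iv) We prove a matching algorithm only for $r$-XORSAT. Neither theorem asserts hardness for unmodified instances.

\medskip

Theorem~\ref{tmain} rests on the following structural result. It attaches to each assignment a fingerprint $\beta$, which is correlated with the assignment and is almost constant over a ball of fixed radius.

\begin{theorem}\label{tfinger}
Under the hypotheses of Theorem~\ref{tmain}, there are $\rho,\theta>0$ such that the following holds for every $\eps>0$. From $G$ and independent randomness we can define a set $\T\subseteq[q]^n$, and probability vectors $\beta_v(\tau)$ on $[q]$ for all variables $v$ and assignments $\tau$. Membership in $\T$ and the vectors $\beta_v(\tau)$ are computable in polynomial time, and a.a.s., for $\s\sim\mu_G$:
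\begin{enumerate}
\item[(a)] $\s\in\T$ and $\sum_v\beta_v(\s)(\s_v)\ge(1/q+\theta)n$;
\item[(b)] every $\tau\in\T$ within Hamming distance $2\rho n$ of $\s$ has $\sum_v|\beta_v(\tau)-\beta_v(\s)|\le\eps n$.
\end{enumerate}
\end{theorem}

Most of the paper is devoted to Theorem~\ref{tfinger}. The idea is to count the clusters at a small distance $\delta$ from a given cluster. Section~\ref{sbethe} bounds the exponent of their expected number by $O(\delta\log^{-3/2}(1/\delta))$. Section~\ref{sfinger} shows that deleting constraints raises this exponent at rate $\Omega(\delta)$. Together these force a non-negative exponent to reach a fixed positive constant, which is impossible when $\delta$ is small.

Throughout, $|\cdot|$ is the Euclidean norm, and $C,\kappa$ are positive constants that may change from line to line. In Sections~\ref{stree}--\ref{sbethe} the model is soft.

\section{The planted model and sparse sets}

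In the \emph{planted model} $\Pr^*$, the assignment $\s$ is uniform. Given $\s$, the constraints form a Poisson process in which $(\psi;v_1,\dots,v_r)$ has intensity $cn^{1-r}p(\psi)\psi(\s_{v_1},\dots,\s_{v_r})$. It converges locally to the broadcast law.

Relative to an independent pair consisting of $G(n,c)$ and a uniform $\s$, the planted model has density $w_G(\s)e^{cn(1-\Psi(x))}$, where $x$ is the empirical distribution of $\s$. The second factor is $e^{o(n)}$ when $x$ tends to the uniform distribution. By (S3) it is at least 1, so for every event $A$,
\begin{equation}\label{eplant}
\E\big[Z\,\mu_G\{\s:(G,\s)\in A\}\big]\le q^n\,{\Pr}^*(A).
\end{equation}

\begin{lemma}\label{lsparse}
For every sufficiently small $\eps>0$, a.a.s.\ in the planted model every set $U$ of at most $\eps n$ variables satisfies
\[
\sum_a(|a\cap U|-1)_+\le\Big(1+\frac{C}{\log(1/\eps)}\Big)|U| .
\]
\end{lemma}

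\begin{proof}
Let $|U|=u$ and let $S$ be the sum. The numbers of constraints with $j$ positions in $U$ are independent Poisson variables with means at most $Cn(u/n)^j$. Hence $\E(n/u)^S\le e^{Cu}$. The expected number of sets of size $u$ with $S\ge(1+\eta)u$ is therefore at most $(e^{C+1}(u/n)^\eta)^u$. For $\eta=(C+2)/\log(1/\eps)$, the sum over $u\le\eps n$ is $o(1)$.
\end{proof}

Call two variables adjacent if they share a constraint. By Lemma~\ref{lsparse}, and since there are $O(n)$ constraints, a.a.s.\ every set $U$ spans at most $C|U|$ adjacent pairs. So these pairs can be oriented with bounded outdegrees. Apply $2f_vf_w\le\sqrt Lf_v^2+f_w^2/\sqrt L$ to each pair $v\to w$. If $f\ge0$ vanishes on all variables of degree more than $L$, we obtain
\begin{equation}\label{eroot}
\sum_{v\sim w}f_vf_w\le C\sqrt L\sum_vf_v^2 .
\end{equation}

\begin{observation}\label{opath}
Let $0<\eta\le1/8$. Suppose that a bipartite multigraph has minimum degree at least 2, has $u\ge1$ variables on one side, and has at most $\eta u$ more edges than nodes. Then some component is a cycle, or some path of degree-2 nodes contains at least $1/(4\eta)$ variables.
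\end{observation}

\begin{proof}
The sum of $\deg-2$ over all nodes is at most $2\eta u$. So at most $2\eta u$ nodes have degree above 2, and their total degree is at most $6\eta u$. If no component is a cycle, then at least $3u/4$ variables lie on at most $3\eta u$ maximal paths of degree-2 nodes.
\end{proof}

\section{Stability of reconstruction}\label{stree}

We use the following standard facts~\cite{georgii,mm}. Given $T$ and the tail, $\s$ is a Markov field described by the belief propagation equations. Let $m_{v\to a}$ be the analogue of $b_v$ after the constraint $a$ is removed. Then the law at $a$ is proportional to $\psi_a\prod_{v\in a}m_{v\to a}$. Also $b_v\propto\prod_{a\ni v}m_{a\to v}$, where $m_{a\to v}\propto b_v/m_{v\to a}$.

An \emph{observation} $O$ is a random variable generated from $T$, the tail and independent randomness. The law of $\s_o$ given $O$ is $\E[b_o\mid O]$. The \emph{deficiency} of $O$ is
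\[
D(O)=\E\big|b_o-\E[b_o\mid O]\big|^2 .
\]
Let $O^\ell$ be the observation consisting of the first $\ell$ generations of $T$, together with $O$ applied to the subtree below each variable at depth $\ell$.

\begin{lemma}\label{lstable}
For almost every $c_0>\crec$ there are $\ell\ge1$, $\eps>0$ and $c_1>c_0$ such that, for all $c\in[c_0,c_1]$, $D(O)\le\eps$ implies $D(O^\ell)\le D(O)/2$.
\end{lemma}

\begin{proof}
For a variable $v$, delete its descendants and condition on the remaining tree and its tail. Let $\pi_v$ be the law of $\s_v$, and let $\Gamma_v$ be the covariance matrix between the indicator vectors of $\s_o$ and $\s_v$. Further evidence about $\s_v$, with likelihood vector $f$, shifts the law of $\s_o$ by
\begin{equation}\label{eshift}
\Gamma_vf/\langle\pi_v,f\rangle .
\end{equation}
Put $a_\ell(c)=\E\sum\|\Gamma_v\|^2$, summing over the variables at depth $\ell$. We first show that $a_\ell(c)\to0$ for almost every $c>\crec$. This step does not use softness.

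Let $Q_R(c)$ be the mean squared norm of the law of $\s_o$ given $T$ and the values at depth $R$. By the derivative formula for Poisson processes and the martingale property, $Q_R'(c)$ is $r$ times the expected sum, over $v$ at depth less than $R$, of the squared shift caused by giving $v$ one more child constraint.

Keep only those $v$ that are childless, which costs a factor $e^{-rc}$. When $\s_v$ is uniform, the likelihood vector $f$ of the new constraint has a permutation-invariant law, by (S2). So its covariance is a multiple of the identity on zero-sum vectors. On compact subsets of $(\crec,\infty)$, this multiple is bounded below uniformly in $R$. Since $f$ is bounded, \eqref{eshift} has mean square at least $\kappa\|\Gamma_v\|^2$, with depth $R$ in place of the tail. Now $Q_R\le1$, so Fatou's lemma shows that $\sum_\ell a_\ell$ is locally integrable. Fix $c_0$ with $a_\ell(c_0)\to0$.

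The function $\E|b_o|^2=\inf_RQ_R$ is increasing and upper semicontinuous, so it is right-continuous. Coupling $T_{c_0}\subseteq T_c$, we deduce that $b_o$ at density $c$ tends in $L^2$ to $b_o$ at density $c_0$, as $c\downarrow c_0$.

Now start from $O^\ell$ and reveal, one at a time, the full subtrees and tails below the variables at depth $\ell$. The mean squared increments of the law of $\s_o$ sum to $D(O^\ell)$. Each increment is a difference of two terms of the form \eqref{eshift}, in which $\Gamma_v$ is replaced by the covariance $\widetilde\Gamma_v$ given the current evidence at the other variables. The denominators are bounded below, by softness. The evidence below $v$ is independent of the rest given $\s_v$. Hence
\begin{equation}\label{econtract}
D(O^\ell)\le C\,D(O)\,\E\sum_v\|\widetilde\Gamma_v\|^2,
\end{equation}
with $C$ independent of $\ell$. As $c\downarrow c_0$ and $D(O)\to0$, the last factor tends to $a_\ell(c_0)$, by dominated convergence. Choose $\ell$ first, and then $\eps$ and $c_1$.
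\end{proof}

Fix such a $c_0$. For $c\in[c_0,c_1]$, declare each constraint \emph{basic} with probability $c_0/c$, and regard these flags as part of the tree or instance. For a basic constraint $a$, compute the $r$ messages $m_{v\to a}$ in the forest of basic constraints. Let the label $Y_a$ consist of these messages, rounded to a fixed finite grid.

Below, a ``function'' is measurable and commutes with isomorphisms. A \emph{local rule} is a function of a ball of fixed radius that is constant outside finitely many isomorphism classes. Every function is a limit in probability of local rules.

\begin{corollary}\label{clabel}
If the grid is fine enough and $c_1$ is close enough to $c_0$, then for all $c\in[c_0,c_1]$:
\begin{enumerate}
\item[(a)] $b$ is a function of $(T,Y)$, approximated in $L^2$ by local rules uniformly in $c$;
\item[(b)] $Y$ is a function of $(T,b)$;
\item[(c)] given $(T,Y)$, the assignment $\s$ is the Markov field described above.
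\end{enumerate}
\end{corollary}

\begin{proof}
Let $O$ consist of the basic constraints at the root, with the rounded messages that they receive from their children. By the right-continuity shown above, we can make $D(O)\le\eps$. Then $D(O^{j\ell})\le2^{-j}\eps$, and the estimator based on $O^{j\ell}$ does not depend on $c$. This proves (a).

The marginals $b$ determine the messages (see Section~\ref{scount}), and hence the law of $\s$ given the tail. As $Y$ is tail-measurable, this gives (b), and together with (a) it gives (c).
\end{proof}

\section{Counting labellings}\label{scount}

Let $\xi$ be a labelling, from a finite alphabet, of the variables or constraints of a planted instance $(G,\s)$. Its \emph{profile} is the law of the labelled instance seen from a uniform variable, with the topology of local weak convergence. Let $J$ be a law of $(T,\s,\xi)$ that extends the broadcast law. Define
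\[
h(J)=\inf_{\U}\ \limsup_{n\to\infty}\frac1n\log\E^*\#\{\xi:\text{the profile of }(G,\s,\xi)\text{ lies in }\U\},
\]
where $\U$ ranges over the neighbourhoods of $J$. We also write $h(\s,\xi)$. The function $h$ is upper semicontinuous. We only consider unimodular laws, that is, laws obeying the mass transport principle.

For any $K$, outside an event of probability $e^{-Kn}$, the instance has $o(n)$ variables on short cycles, and any $o(n)$ variables meet $o(n)$ constraints. So we can assume both properties when computing $h$.

For probability vectors $x=(x_1,\dots,x_r)$, put
\[
\phi_\psi(x)=\max_P\big\{\E_P\log\psi-\KL(P\,\|\,x_1\otimes\dots\otimes x_r)\big\},
\]
where $P$ ranges over the couplings of $x_1,\dots,x_r$. The maximiser is $P_{\psi,x}=\psi\prod_jx_je^{\lambda_j}$. Up to additive constants, the vectors $\lambda_j$ are determined by
\[
\lambda_j(t)=-\log\sum_{s:s_j=t}\psi(s)\prod_{i\ne j}x_i(s_i)e^{\lambda_i(s_i)} .
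\]
Each $\lambda_j$ has bounded oscillation, so $\kappa\le P_{\psi,x}/\prod_jx_j\le C$.

Suppose that the linearisation of these equations, modulo constants, annihilates $(\nu_j)$. Then $\sum_j\nu_j(s_j)$ has variance zero under $P_{\psi,x}$. So each $\nu_j$ is constant on the support of $x_j$, and the equations make it constant everywhere. By the implicit function theorem, $\phi_\psi$ is smooth on the closed product of simplices. Its gradient is $\nabla_j\phi_\psi=-\lambda_j$, modulo constants.

The belief propagation equations say that the law at $a$ given the tail is $P_{a,b}$, with $\lambda_v=-\log m_{a\to v}$. Hence
\begin{equation}\label{ebp}
\log b_v=\sum_{a\ni v}\nabla_v\phi_a(b)+\text{constant}.
\end{equation}
For a family $x$ of probability vectors on the variables of $T$, and for an assignment $\tau$, define the \emph{Bethe functional} and the \emph{energy} by
\[
\B(x)=\E\Big[H(x_o)+\frac1r\sum_{a\ni o}\phi_a(x)\Big],\qquad e(\tau)=\E\,\frac1r\sum_{a\ni o}\log\psi_a(\tau),
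\]
where $H$ is entropy. The next lemma adapts the counting behind the annealed entropies of~\cite{bowen,bc,bbs}.

\begin{lemma}\label{lcount}\leavevmode
\begin{enumerate}
\item[(a)] If $\xi'$ is a function of $(T,\s,\xi)$, then $h(\s,\xi,\xi')=h(\s,\xi)$.
\item[(b)] If $\tau$ is an assignment and $x_o$ is the law of $\tau_o$ given $(T,\s)$, then $h(\s,\tau)+e(\tau)\le\B(x)$.
\item[(c)] Let $x$ be a function of $(T,\s,\xi)$. Given these, let $\tau$ be the Markov field with marginals $x_v$ and $P_{a,x}$. Then $h(\s,\xi,\tau)+e(\tau)\ge h(\s,\xi)+\B(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), take a local rule that computes $\xi'$ with error probability $\eps$. Applying it gives one inequality. For the other, every $\xi'$ that is counted agrees with the rule outside $O(\eps n)$ places. Let $\eps\to0$.

For (b) and (c), fix $R$. The \emph{class} of an incidence $(v,a)$ is the pair of labelled trees of depth $R$ obtained by unfolding the instance on its two sides. The \emph{type} of a node is its label together with the classes of its incidences. Rewire the instance by permuting the variable ends uniformly within each class. By induction on the depth, this preserves all classes. It also preserves the planted probability, so we may average over rewirings.

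As the neighbourhoods shrink, the number of types is $o(n)$. Prescribe the empirical law of $\tau$ on each type of variable and each type of constraint. There are $e^{o(n)}$ such prescriptions. Write $P_v$, $P_a$ and $P_{va}$ for the resulting laws on the type of $v$, the type of $a$ and the class of $(v,a)$. Choose a value for each variable and an $r$-tuple for each constraint, and ask that the rewiring join equal values. By Stirling's formula, the expected number of $\tau$ that obey a consistent prescription is
\begin{equation}\label{estirling}
\exp\Big(\sum_vH(P_v)+\sum_aH(P_a)-\sum_{(v,a)}H(P_{va})+o(n)\Big).
\end{equation}

In (b), these entropies tend to conditional entropies given the types and classes. As $R\to\infty$, they tend to the conditional entropies given $(T,\s)$. Adding the energy and using the definition of $\phi$ gives $\B(x)$ as an upper bound.

In (c), upper semicontinuity lets us assume that $x$ is a local rule. Take $R$ much larger than its radius and than the depth of the target neighbourhood. Prescribe $P_v=P_{va}=x_v$ and $P_a=P_{a,x}$, allowing $o(n)$ mismatches for rounding. Then \eqref{estirling} is $\exp(n(\B(x)-e(\tau))+o(n))$. Explore the conditioned rewiring from one or two random roots. Each new node is reached through a uniform incidence of the required class and value, so its values follow the transition law of the Markov field. The profile therefore concentrates in the target neighbourhood.
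\end{proof}

\section{Bounding the Bethe functional}\label{sbethe}

In this section $c\in[c_0,c_1]$, and all constants are uniform in $c$. By \eqref{ebp} and mass transport,
\begin{equation}\label{ebreg}
\B(b)-\B(x)=\E\Big[\KL(x_o\|b_o)+\frac1r\sum_{a\ni o}k_a(x)\Big],
\end{equation}
where
\[
k_a(x)=\phi_a(b)+\nabla\phi_a(b)\cdot(x-b)-\phi_a(x)=\KL(P_{a,x}\|P_{a,b})-\sum_{v\in a}\KL(x_v\|b_v).
\]
We first consider changes on a sparse set.

\begin{lemma}\label{lforest}
Let $y$ be a function of $(T,\s)$ with $\Pr(y_o\ne b_o)\le\eps$, where $\eps$ is small. Then $\B(y)-\B(b)\le C\eps^\kappa\,\E|y_o-b_o|^2$.
\end{lemma}

\begin{proof}
Approximate $b$ and $y$ by local rules, keeping the bound $b_v\ge e^{-C(1+\deg v)}$, and apply them to a planted instance. The set $U$ on which they differ a.a.s.\ has size at most $2\eps n$. Write $\KL_v=\KL(y_v\|b_v)$. By \eqref{ebreg}, it suffices to show that
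\[
\sum_v\KL_v+\sum_ak_a(y)\ge-C\eps^\kappa\sum_v|y_v-b_v|^2-o(n).
\]
Let $M=\lfloor\kappa\log(1/\eps)\rfloor$. Since $k_a$ is bounded, we can discard the $o(n)$ constraints on cycles with at most $M$ variables.

We now delete nodes from the bipartite graph of variables and constraints. The \emph{cost} of the surviving graph is
\[
\sum_v\KL_v+\sum_a\Big(\KL_a-\sum_{v\in a}\KL_v\Big),
\]
where $\KL_a$ is the divergence between the marginals of $P_{a,y}$ and $P_{a,b}$ on the surviving variables of $a$. Taking marginals reduces divergence. So the cost does not increase when we delete a variable outside $U$, or any node of degree at most 1.

Suppose that no such deletion is possible and the graph is non-empty. Lemma~\ref{lsparse} and Observation~\ref{opath} give a path of degree-2 nodes through variables $v_1,\dots,v_M$. Delete the nodes strictly between $v_1$ and $v_M$. Their contribution to the cost is the divergence between the two Markov chains that $y$ and $b$ define along the path, minus $\KL_{v_1}+\KL_{v_M}$.

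Let $P$ and $B$ be the laws of the pair of endpoints under these chains. Each step of the second chain has density between $\kappa$ and $C$ with respect to its marginals. By Doeblin's argument, $B=(1+g)\,b_{v_1}\otimes b_{v_M}$ with $|g|\le Ce^{-\kappa M}$. So the contribution is at least
\[
\KL(P\|y_{v_1}\otimes y_{v_M})-\E_P\log(1+g)\ge-\log\E_{y_{v_1}\otimes y_{v_M}}(1+g)\ge-\E_{y_{v_1}\otimes y_{v_M}}\,g .
\]
The function $g$ integrates to zero against each of $b_{v_1}$ and $b_{v_M}$. Hence the last expression is at least $-Ce^{-\kappa M}|y_{v_1}-b_{v_1}|\,|y_{v_M}-b_{v_M}|$.

The endpoints now have degree 1 and are deleted in turn, so no variable is charged twice. We repeat until the graph is empty.
\end{proof}

\begin{lemma}\label{lbethe}
Let $(T,\s,b')$ be unimodular, with $(T,b')$ distributed as $(T,b)$. Put $x_o=\E[b'_o\mid T,\s]$, and suppose that $\delta=\E|b'_o-b_o|^2$ is small and positive. Then
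\[
\B(x)-\B(b)\le C\delta\log^{-3/2}(1/\delta).
\]
\end{lemma}

\begin{proof}
We separate the large and small differences with a slowly varying cutoff, as in the IMS localisation formula for Schr\"odinger operators. Put
\[
\Delta=b'-b,\quad\bar\Delta=x-b,\quad\Lambda=\log(1/\delta),\quad L=\Lambda/\sqrt{\log\Lambda},\quad W=\lfloor\kappa\Lambda\rfloor .
\]
Let $S$ be the set of variables with degree above $L$, or with $\E[|\Delta_v|^2\mid T,\s]>\sqrt\delta$. Then $\Pr(o\in S)\le2\sqrt\delta$. Outside $S$ we have $|\bar\Delta_v|\le\delta^{1/4}$, and all entries of $b_v$ and $b_v'$ are at least $e^{-CL}=\delta^{o(1)}$.

Let $\chi_v$ equal 1 within distance 2 of $S$, and decrease linearly to 0 at distance $W+2$. By mass transport and Cauchy--Schwarz, $\Pr(\chi_o>0)\le\delta^{1/4}C^W\le\delta^{1/8}$, if the constant in $W$ is small. So Lemma~\ref{lforest} applies to $y=b+\chi\bar\Delta$, and gives $\B(y)-\B(b)\le C\delta^{1+\kappa}$.

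The terms of \eqref{ebreg} that differ for $x$ and $y$ involve only variables outside $S$. Expand them to second order. The total error is $\delta^{5/4-o(1)}$. Write $F_v=\operatorname{diag}(1/b_v)$ and $H^a_{vw}=\nabla_v\nabla_w\phi_a(b)$, and use the identity
\[
2(1-\chi_v\chi_w)=(1-\chi_v^2)+(1-\chi_w^2)+(\chi_v-\chi_w)^2 .
\]
Up to that error, $\B(y)-\B(x)$ equals
\begin{align*}
&\frac12\,\E\Big[(1-\chi_o^2)\,\bar\Delta_o\cdot\Big(F_o\bar\Delta_o-\sum_{a\ni o}\sum_{w\in a}H^a_{ow}\bar\Delta_w\Big)\Big]\\
&\qquad-\frac14\,\E\sum_{a\ni o}\sum_{w\in a}(\chi_o-\chi_w)^2\,\bar\Delta_o\cdot H^a_{ow}\bar\Delta_w .
\end{align*}

In the first line we may replace $\bar\Delta$ by $\Delta$ inside the large parentheses, because everything else is a function of $(T,\s)$. Both $b$ and $b'$ satisfy \eqref{ebp}. Subtracting the two equations shows that the parentheses then contain a constant vector, plus an error of at most $\delta^{-o(1)}\sum_w|\Delta_w|^2$, where $w$ ranges over $o$ and its neighbours. The constant vector is orthogonal to $\bar\Delta_o$. So the first line has absolute value at most $\delta^{5/4-o(1)}$.

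Inequality \eqref{eroot} passes to functions of $(T,\s)$, by approximation with local rules. It bounds the second line by $C\sqrt L\,\delta/W^2\le C\delta\Lambda^{-3/2}$.
\end{proof}

\section{Proof of Theorem~\ref{txor}}

\begin{proof}[Proof of Theorem~\ref{txor}(a)]
A.a.s.\ the 2-core is empty. So peeling and back-substitution produce a uniform solution $X$ of the unmodified system in linear time. We output $X$.

A.a.s.\ any two solutions are joined by a sequence of solutions, each differing from the last on at most $n^{O(\delta)}$ variables. This is proved in~\cite{gm} for $c=c_r^*-n^{-\delta}$, and in~\cite{am} for constant $c<c_r^*$. So the kernel is spanned by vectors of weight at most $n^{O(\delta)}$.

Let $\pi$ be the restriction to the at most $4n^\gamma$ original variables that occur in added constraints. Choose some of the spanning vectors whose images under $\pi$ form a basis for the image of the kernel. Draw $\s\sim\mu_{G^+}$ independently of $X$, and add to $X$ the combination of the chosen vectors whose image is $\pi(\s-X)$. The result is uniform among the solutions with restriction $\pi\s$, so it has the law of $\s$ on the original variables. It differs from $X$ in at most $n^{\gamma+O(\delta)}$ places.
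\end{proof}

For part (b), call a variable \emph{heavy} if it has degree at least 3 in the 2-core. We use a version of expander decoding~\cite{ss}.

\begin{lemma}\label{ldecode}
In the setting of Theorem~\ref{txor}(b), a.a.s.\ the following holds. From any vector within distance $n^{1-51\delta}$ of a solution $\s$, we can compute the values of $\s$ on all heavy variables in polynomial time.
\end{lemma}

\begin{proof}
Condition on the degree sequence of the core and use the configuration model. A.a.s.\ the core has linear size and maximum degree at most $\log n$. Moreover, the fraction of variable-copies that belong to variables of degree 2 is at most $(1-\kappa n^{-\delta/2})/(r-1)$. See~\cite[Section 5]{gm}, and~\cite{am} for constant $c$.

Form a graph on the core equations, whose edges are the degree-2 variables. The first $n^{2\delta}$ steps in the exploration of a component are dominated by a branching process with bounded offspring and mean $1-\kappa n^{-\delta/2}$. So a.a.s.\ every component has size at most $n^{2\delta}$. Call the sum of the equations in a component a \emph{check}. The checks involve only heavy variables. Given the graph, the copies of heavy variables are matched uniformly to the $\Theta(n)$ remaining positions.

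For a set $S$ of $s$ heavy variables, let $z(S)$ be the number of its copies minus the number of checks that they meet. Expose these copies in turn. Each lands in a check that has already been met with probability $O(sn^{2\delta-1}\log n)$. So the expected number of sets of size $s$ with $z(S)>13s/12$ is at most
\[
(en/s)^s(sn^{3\delta-1})^{13s/12}.
\]
The sum over $s\le n^{1-50\delta}$ is $o(1)$. We may therefore assume that $z(S)\le13s/12$ for all sets in this range.

Suppose that such a set $S\ne\emptyset$ is the set of heavy variables with wrong values. Call a copy of a variable in $S$ \emph{lonely} if its check contains no other such copy. Each lonely copy violates its check, and there are at least $3s-2z(S)\ge5s/6$ of them.

We claim that flipping at most three variables reduces the number of violated checks. If some variable of $S$ has at most one non-lonely copy, flip it. Otherwise the non-lonely copies form a graph to which Observation~\ref{opath} applies with $\eta=1/12$. So we find a cycle component with at most three variables, or three consecutive variables on a path of degree-2 nodes. Each of these variables has a lonely copy. Flipping them repairs at least one check and breaks none in the first case. It repairs at least three and breaks at most two in the second.

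The algorithm makes improving flips of at most three variables for as long as it can. The number of violated checks starts at no more than $n^{1-51\delta}\log n$ and decreases. By the bound $5s/6$, the error set never leaves the range above. So the algorithm stops with $S=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{txor}(b)]
Since $c$ is bounded away from $c_r^{\rm sat}$, a.a.s.\ the system is satisfiable and the core has $\Theta(n)$ more variables than equations~\cite{ps,gm}. The kernel vectors of the core that vanish on the heavy variables form the cycle space of the graph above. An exploration closes a cycle with probability $O(n^{4\delta-1})+o(1)$, so this space a.a.s.\ has dimension $o(n)$. Gaussian elimination therefore finds $\Theta(n)$ heavy variables on which every assignment extends to a solution.

Given a 3-CNF formula $F$, choose $n$, polynomial in the size of $F$, so that this size is at most $n^\gamma$. Generate the random system; we can try every number of equations up to $n$. Add the clauses of $F$ on some of those heavy variables. If $F$ is satisfiable, this is an $n^\gamma$-modification. Run the solver and decode its output by Lemma~\ref{ldecode}. For $K\ge51$, this satisfies $F$ with probability at least $1/3-o(1)$. Hence $\mathrm{NP}=\mathrm{RP}$.
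\end{proof}

\section{Proof of Theorem~\ref{tmain}}

For general models we have no efficient decoder. We let a prover do the decoding instead, and use Theorem~\ref{tfinger} to prevent cheating.

Take $\rho$ and $\theta$ from Theorem~\ref{tfinger}, and suppose that an $(\eps n,\rho n)$-robust sampler exists. We may assume that $\eps<1$. Apply that theorem with precision $\eps\theta/100$. Let $U$ be a uniform set of $u=\lfloor\eps n/10\rfloor$ variables. Let $\s^0,\s^1$ be independent samples from $\mu_G$, and let $\mu^i$ be $\mu_G$ conditioned to agree with $\s^i$ on $U$. Define
\[
t(\tau)=\frac1u\sum_{v\in U}\beta_v(\tau)(\s^0_v).
\]

If $\s\sim\mu^0$, then $(G,U,\s^0|_U,\s)$ has the same law as $(G,U,\s^0|_U,\s^0)$. So a.a.s.\ $\s$ satisfies Theorem~\ref{tfinger}(a). Since $U$ is independent of $(G,\s)$, also $t(\s)\ge1/q+\theta-o(1)$.

If $\s\sim\mu^1$, then given $G$, it is a sample from $\mu_G$ that is independent of $U$ and $\s^0$. So a.a.s.\ it satisfies Theorem~\ref{tfinger}(b). We claim that also $t(\s)=1/q+o(1)$. Let $z^i\in\mathbb R^{qn}$ be the centred indicator vector of $\s^i$. Averaging over $\s^0,\s^1$ for fixed $G$, every vector $y$ satisfies
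\[
\E\langle y,z^0\rangle^2\le|y|^2\big(\E\langle z^0,z^1\rangle^2\big)^{1/2}.
\]
By replica symmetry, the right side is a.a.s.\ $|y|^2o(n)$. Take $y$ to be $\beta(\s)$ restricted to $U$.

Finally, a.a.s.\ the pattern $\s^1|_U$ has $\mu_G$-probability at least $q^{-u}/n$. For each large $n$, we can therefore fix $G$, $U$, $\s^0$, $\s^1$ and the auxiliary randomness so that this bound holds, the sampler succeeds on $G$, and the conclusions of the last two paragraphs hold with probability $1-o(1)$ over $\s$. These data are our advice.

Given a 3-CNF formula $F$, choose $n$ with $u$ much larger than the size of $F$. Build $G^+$ by adding the variables of $F$, a switch $i\in\{0,1\}$ and $2u$ dummy variables, with the following constraints:
\begin{itemize}
\item the assignment agrees with $\s^i$ on $U$;
\item if $i=0$, then all the other new variables take a fixed value;
\item if $i=1$, then $F$ is satisfied.
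\end{itemize}
This is an $\eps n$-modification. If $F$ is unsatisfiable, then $\mu_{G^+}$ has marginal $\mu^0$ on the original variables. If $F$ is satisfiable, then $i=1$ has weight at least $q^uZ/n$, while $i=0$ has weight at most $Z$. So the marginal is within $o(1)$ of $\mu^1$ in total variation.

Arthur runs the sampler on $G^+$ with public coins, and obtains $X$. Merlin must supply some $\tau\in\T$ within distance $\rho n$ of $X$ such that $t(\tau)\ge1/q+\theta/2$.

If $F$ is unsatisfiable, then with probability at least $2/3-o(1)$, the sample $\s$ coupled to $X$ is a valid answer. Now let $F$ be satisfiable. With probability at least $2/3-o(1)$, the output $X$ is within $\rho n$ of some $\s$ that satisfies Theorem~\ref{tfinger}(b) and has $t(\s)=1/q+o(1)$. Then every $\tau\in\T$ within $\rho n$ of $X$ has $t(\tau)\le1/q+\theta/10+o(1)$, and Merlin has no answer. Hence
\[
\mathrm{coNP}\subseteq\mathrm{AM/poly}=\mathrm{NP/poly}.
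\]

For Remark (iii), add a $q$-clique to name the colours, and express the constraints by the standard colouring gadgets. This requires reducing $u$ by a constant factor. The switch and the clique determine the colours on $U$, so the gadgets change only the relative weight of the two cases, by a factor $e^{O(u)}$. We outweigh this with $Cu$ dummy vertices, each having $q-1$ available colours when $i=1$ and $q-2$ when $i=0$. Finally, we replace $t$ by its maximum over all renamings of the colours in $\s^0$.\qed

\section{Proof of Theorem~\ref{tfinger}}\label{sfinger}

Consider a soft model, with $c_0$, $c_1$ and $Y$ as in Corollary~\ref{clabel}. For $c\in[c_0,c_1]$ and $d>0$, let $\K_c(d)$ be the set of unimodular laws of $(T_c,\s,Y')$ such that:
\begin{itemize}
\item $(T,\s)$ has the broadcast law, and $(T,Y')$ has the same law as $(T,Y(\s))$;
\item the expected number of basic constraints $a\ni o$ with $Y'_a\ne Y_a(\s)$ is $d$.
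\end{itemize}
This set is compact. Indeed, both marginals are fixed, so the approximation of $Y(\s)$ by local rules is uniform over it.

\begin{proposition}\label{pgap}
There is a $d_0>0$ such that $h(J)<0$ whenever $0<d\le d_0$ and $J\in\K_{c_1}(d)$.
\end{proposition}

To handle hard constraints, we add noise. The \emph{$\eta$-softening} of a model replaces each $\psi$ by $(\psi+\eta)/(1+\eta)$.

\begin{lemma}\label{lsoft}
For every admissible model and every $c>\crec$, there is an $\eta\ge0$ such that the $\eta$-softening is soft and has reconstruction threshold less than $(1+\eta)c$.
\end{lemma}

We defer these two proofs to the subsections below.

\begin{proof}[Proof of Theorem~\ref{tfinger}]
Take $\eta$ from Lemma~\ref{lsoft}, and choose $c_0<c_1<(1+\eta)c$ for the softened model. Form $\widetilde G$ from $G$ as follows. Add $\mathrm{Po}(\eta cn)$ uniformly placed constraints, soften every constraint, keep each with probability $c_1/((1+\eta)c)$, and assign the flags. If $(G,\s)$ is planted, then $(\widetilde G,\s)$ is planted for the softened model at density $c_1$. From now on, $T$, $b$ and $Y$ refer to that model.

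Let $2\theta=\E\,b_o(\s_o)-1/q=\E|b_o|^2-1/q>0$. Call a unimodular law of $(T,\s,\tau)$ a \emph{joining} if $(T,\s)$ and $(T,\tau)$ both have the broadcast law. Approximating $Y$ by a local rule, we can choose $\rho>0$ so that every joining with $\Pr(\s_o\ne\tau_o)\le2\rho$ gives $d\le d_0$ for $Y'=Y(\tau)$.

Given $\eps$, let $\beta$ be a rational-valued local rule of $(T,\s)$ with $\E|\beta_o-b_o|<\min(\eps/3,\theta/2)$. Let $\T$ be the set of $\tau$ for which the profile of $(\widetilde G,\tau)$ lies in a neighbourhood $\U$ of the broadcast law. We take $\U$ to be defined by the frequencies of finitely many balls. By bounded differences, (a) fails with planted probability $e^{-\Omega(n)}$.

We claim that, for small enough $\U$, the same holds for (b). Suppose not. By compactness, there is a joining with
\[
\Pr(\s_o\ne\tau_o)\le2\rho,\qquad\E|\beta_o(\s)-\beta_o(\tau)|\ge\eps,
\]
and with the following property. For each of its neighbourhoods, along some subsequence of $n$, with planted probability $e^{-o(n)}$ some $\tau$ puts the profile of $(\widetilde G,\s,\tau)$ in that neighbourhood.

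Applying local approximations of $Y$ to these $\tau$ gives $h(\s,Y(\tau))\ge0$. So $Y(\tau)=Y(\s)$, by Proposition~\ref{pgap}. Then $b(\tau)=b(\s)$ by Corollary~\ref{clabel}, which contradicts the choice of $\beta$.

Since a.a.s.\ $Z\ge q^ne^{-o(n)}$, the theorem now follows from \eqref{eplant}.
\end{proof}

\subsection{Proof of Proposition~\ref{pgap}}

For $J\in\K_c(d)$, let $b'$ be the marginals determined by $(T,Y')$, and put $\delta(J)=\E|b'_o-b_o|^2$. By Corollary~\ref{clabel}(b), $\delta(J)>0$. By Corollary~\ref{clabel}(a) and mass transport, $\delta(J)\to0$ as $d\to0$, uniformly in $J$ and $c$. We assume that $d$ is small.

\begin{lemma}\label{lupper}
Every $J\in\K_c(d)$ has $h(J)\le C\delta(J)\log^{-3/2}(1/\delta(J))$.
\end{lemma}

\begin{proof}
Given $(T,\s,Y')$, draw $\tau$ from the Markov field with marginals $b'$. By Corollary~\ref{clabel}(c), $Y'=Y(\tau)$. Put $x_o=\E[b'_o\mid T,\s]$. The three parts of Lemma~\ref{lcount} give
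\[
h(J)+\B(b')\le h(\s,Y',\tau)+e(\tau)=h(\s,\tau)+e(\tau)\le\B(x).
\]
Since $\B(b')=\B(b)$, Lemma~\ref{lbethe} completes the proof.
\end{proof}

The next lemma uses the classical fact that resampling increases free energy; see~\cite{shriver} for this argument on trees.

\begin{lemma}\label{ltherm}
Suppose that $J$ maximises $h$ on $\K_c(d)$ and $h(J)>-\infty$. Then, given $(b_o,b'_o)$, the value $\s_o$ has law $b_o$.
\end{lemma}

\begin{proof}
It suffices to show that, given $T$, $Y'$ and all the other values, $\s_o$ has law proportional to $\prod_{a\ni o}\psi_a$. By unimodularity and softness, the corresponding statement then holds for every ball around $o$, and we let the ball grow.

Suppose that this fails. Then it fails when we condition on some ball of radius $R\ge1$. Give the variables independent uniform marks, and let $I$ be the set of variables whose mark is smallest within distance $R$. Resample the values on $I$ from the laws above, and let $\widetilde J$ be the resulting law.

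The assignment still has the broadcast law. Since no two variables of $I$ are adjacent, the Markov property shows that $b$ is a function of the values outside $I$. So $b$, and hence $Y$, is unchanged. Thus $\widetilde J\in\K_c(d)$.

On finite instances, let $M$ be the measure that gives $(G,\s,Y')$ mass $q^{-n}\Pr(G)w_G(\s)$. We may use $M$ to compute $h$, because the assignments that we count are nearly balanced. Let $\nu$ be its normalised restriction to a small neighbourhood of $J$. The logarithm of the mass of that neighbourhood is $-\KL(\nu\|M)$.

Resampling on $I$ lowers $\KL(\nu\|M)$ by the conditional divergence of $\s_I$ from a product law. This is at least the sum of the single-variable divergences. Averaging over variables with the same ball and using convexity, that sum is at least $\kappa n$, with $\kappa$ independent of the neighbourhood. The resampled measure concentrates near $\widetilde J$. So $h(\widetilde J)>h(J)$, a contradiction.
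\end{proof}

\begin{lemma}\label{lhell}
Let $(b_j,b'_j)$, $1\le j\le r$, be independent copies of $(b_o,b'_o)$ under $J\in\K_c(d)$. Then
\[
\sum_\psi p(\psi)\,\E\big(\psi[b_1,\dots,b_r]-\psi[b'_1,\dots,b'_r]\big)^2\ge\kappa\,\delta(J).
\]
\end{lemma}

\begin{proof}
If not, there is a sequence along which $\delta=\delta(J)\to0$, the density converges, and the left side is $o(\delta)$. By Corollary~\ref{clabel}(a), the law of $b_o$ converges to its law at the limiting density. By (S2) and reconstruction, $\E\,b_ob_o^{\sf T}$ is uniformly positive definite. Write
\[
z_j=(b'_j-b_j)/\sqrt\delta=Ab_j+z_j^\perp,\qquad\E\,z_j^\perp b_j^{\sf T}=0,
\]
where $A$ is a matrix. By multilinearity and independence, $\sum_j\psi[b_1,\dots,z_j,\dots,b_r]\to0$ in $L^2$.

The terms that contain some $z_j^\perp$ are orthogonal to each other and to the remaining terms. By (S2), their total mean square, averaged over $\psi$, is at least $\kappa\,\E|z_1^\perp|^2$. So $z_1^\perp\to0$, and along a subsequence $A\to A_0\ne0$.

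For smooth $f$ we have $\E f(b'_1)=\E f(b_1)$. Dividing by $\sqrt\delta$, we obtain $\E[\nabla f(b_o)\cdot A_0b_o]=0$ in the limit. So the law of $b_o$ is invariant under $e^{tA_0}$ for all real $t$. Its support contains every corner of the simplex, since a root with many child constraints is reconstructed almost perfectly. Hence $e^{tA_0}$ permutes the corners for every $t$. This forces $A_0=0$, a contradiction.
\end{proof}

Suppose now that $h(J)\ge0$ for some $J\in\K_{c_1}(d)$. Let $\Phi(c)$ be the maximum of $h$ on $\K_c(d)$, and let $\delta(c)$ be the value of $\delta$ at a maximiser.

\begin{lemma}\label{lhide}
The function $\Phi$ is non-increasing on $[c_0,c_1]$. For $c>c_0$,
\[
\liminf_{t\downarrow0}\frac{\Phi(c-t)-\Phi(c)}t\ge\kappa\,\delta(c).
\]
\end{lemma}

\begin{proof}
Let $J$ be a maximiser at $c$. Delete each non-basic constraint independently with probability $t/(c-c_0)$. The component of the root has a law $J_t\in\K_{c-t}(d)$.

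Let $\beta$ and $\beta'$ be local rules, of $(T,\s)$ and $(T,Y')$ respectively, that approximate $b$ and $b'$. Evaluate them after the deletion, and give a deleted constraint $a$ the score
\[
g_a=\tfrac12\log\psi_a[\beta']-\tfrac12\log\psi_a[\beta],
\]
where the arguments are the vectors at its $r$ variables. Let $\bar g$ be the mean score of a deleted constraint under $J$.

Perform the same deletion on a finite instance, leaving $G'$. For a labelling with profile near $J$, with probability at least $1/2$ the new profile is near $J_t$ and the scores sum to about $t\bar gn$. On the other hand, given $(G',\s)$, the deleted constraints form a planted Poisson process of density $t$. For each fixed labelling $Y'$, apply Markov's inequality to $\exp(\sum_ag_a)$. Summing over $Y'$ gives
\[
h(J)\le h(J_t)-t\bar g+t\sum_\psi p(\psi)\,\E\big[\psi(\s_1,\dots,\s_r)(e^g-1)\big],
\]
where the expectation is over $r$ independent roots drawn from $J_t$. The same argument with $g=0$ gives $h(J)\le h(J_t)$, so $\Phi$ is non-increasing.

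Let $t\to0$, and then let $\beta\to b$ and $\beta'\to b'$. Each of the two terms of $\bar g$ depends on only one marginal of $J$, and they have the same limit. So $\bar g\to0$. By Lemma~\ref{ltherm}, the last expectation tends to
\[
\E\big[\sqrt{\psi[b]\psi[b']}-\psi[b]\big]=-\tfrac12\,\E\big(\sqrt{\psi[b]}-\sqrt{\psi[b']}\big)^2 .
\]
Now apply Lemma~\ref{lhell}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pgap}]
We have assumed that $\Phi(c_1)\ge0$. So $\Phi>0$ on $[c_0,c_1)$, by Lemma~\ref{lhide}. By Lemma~\ref{lupper}, $\Phi$ is small and
\[
\delta(c)\ge\kappa\,\Phi(c)\log^{3/2}(1/\Phi(c)).
\]
Thus, by Lemma~\ref{lhide}, the positive non-increasing function $\log^{-1/2}(1/\Phi(c))$ has derivative at most $-\kappa$ almost everywhere. Integrating gives
\[
\log^{-1/2}(1/\Phi(c_0))\ge\kappa(c_1-c_0).
\]
This is a positive lower bound on $\Phi(c_0)$ that does not depend on $d$. For small $d$, it contradicts Lemma~\ref{lupper}.
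\end{proof}

\subsection{Proof of Lemma~\ref{lsoft}}

For soft models, take $\eta=0$. On a tree, NAE-SAT becomes hypergraph 2-colouring after relabelling values. So we consider colouring. It suffices to find $c'<c$ and $\eta>0$ for which the softening has reconstruction at density $(1+\eta)c'$.

A constraint whose children send messages $m_1,\dots,m_{r-1}$ gives its parent the likelihood vector $f(s)=1-\prod_jm_j(s)$. So the probability $x$ that $b_o$ is a point mass at density $c'$ satisfies
\[
x=F(x):=\big(1-e^{-\lambda x^{r-1}}\big)^{q-1},\qquad\lambda=\frac{rc'}{q^{r-1}-1}.
\]

\medskip\noindent\emph{Case 1: $x>0$ for some $c'<c$.} Increase $c'$ slightly to a value at which no positive fixed point of $F$ is a tangency; this excludes only a null set of densities. The largest fixed point $x$ then has $F'(x)<1$.

Use the following rule on the softened tree. A constraint excludes $s$ if all its children report $s$. A variable reports $s$ if that is the only colour not excluded. Let $x$ and $y$ be the probabilities of a correct and of a wrong report. They evolve by a map that is smooth in $(x,y,\eta)$, and at $\eta=0$ it fixes $(x,0)$.

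A wrong report requires the true colour to be excluded. To first order, this happens at rate $\lambda(r-1)x^{r-2}y$. It also requires exactly one other colour to survive. Multiplying the two probabilities gives $F'(x)y$. So the Jacobian at $(x,0)$ is triangular, with both diagonal entries equal to $F'(x)$. For small $\eta$ there is therefore a nearby attracting fixed point. Starting the leaves with reports of that law gives reconstruction.

\medskip\noindent\emph{Case 2: $x=0$ for all $c'<c$.} Now every message has full support. By the first part of the proof of Lemma~\ref{lstable}, we can choose $c'\in(\crec,c)$ with $a_\ell(c')\to0$.

We first show that $1/\min_sb_o(s)$ has all moments. Let $V=-\log\min_sf(s)$ for one constraint. Let $W$ be a sum of $\mathrm{Po}(rc')$ independent copies of $V$, so that $1/\min_sb_o(s)$ is dominated by $qe^W$.

We have $f(s)\ge m_j(s')$ for all $j$ and all $s'\ne s$. There are $(r-1)(q-1)\ge2$ such pairs $(j,s')$. Moreover, $-\log m_j(s')$ is at most $\log q$, plus $\log 2$ for each child constraint of $j$, plus the sum of $V$ over those child constraints with $f(s')<1/2$. A constraint has $f(s')<1/2$ for at most one $s'$. So, given the colours of the children, these sums are independent, and each is dominated by $W$. Hence, for large $t$,
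\[
\Pr(V>t)\le C\Pr(W>3t/4)^2+\Pr(\mathrm{Po}(C)>\kappa t).
\]

Suppose that $\alpha\le1$ and $\E e^{\alpha\min(V,M)}\le2$. Then Markov's inequality for $W$, with its summands truncated at $M$, gives $\Pr(V>t)\le Ce^{-3\alpha t/2}$ for $t\le M$. So
\[
\E e^{\alpha\min(V,M)}\le1+\int_0^\infty e^u\min\{\Pr(V>u/\alpha),\,Ce^{-3u/2}\}\,du .
\]
As $V$ is finite, this is at most $3/2$ for small $\alpha$, uniformly in $M$. By continuity in $M$, we get $\E e^{\alpha V}<\infty$. The tail inequality then improves $\alpha$ to $4\alpha/3$, as often as we like. So $V$ and $W$ have all exponential moments. By Jensen's inequality, the resulting moment bounds for $1/\min b_o$ also hold for $\E[b_o\mid O]$, uniformly in $O$.

Next we prove the contraction in Lemma~\ref{lstable} at density $c'$. Let $\tilde b=\E[b_o\mid O^2]$. The denominator in \eqref{eshift} is at least $\min f$. So \eqref{econtract} holds for $O^{\ell+2}$, with $D(O)$ replaced by
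\[
D^*=\E\big[|b_o-\tilde b|^2(\min b_o)^{-2}(\min\tilde b)^{-2}\big].
\]
To bound $D^*$, change the messages at depth 2 one at a time. For a variable $w$ at depth 2, any two colours at $o$ and $w$ extend to a proper colouring of the first two generations. So the unnormalised weight of each root colour is at least $q^{-1}\prod_{w'\ne w}\min m_{w'}$, whatever the message at $w$ is. The reciprocal of this bound has all moments, and it is independent of the subtree below $w$ given $\s_w$. The total weight is at most exponential in the size of the two generations. Hence $D^*\le CD(O)$. It follows that for some $\ell$ and all small $\eps$, $D(O)\le\eps$ implies $D(O^\ell)\le\eps/2$.

Finally, the softened tree is obtained from $T_{c'}$ by attaching spurious constraints at rate $\eta rc'$, each with independent subtrees, and forgetting which constraints are spurious. With probability $1-O_\ell(\eta)$, there are none in the first $\ell$ generations. So passing an observation through $\ell$ softened generations, instead of $\ell$ original ones, adds only $O_\ell(\eta)$ to its deficiency. For small $\eta$, the condition $D\le\eps$ is therefore preserved through any number of blocks of $\ell$ generations. Taking $\eps<\E|b_o|^2-1/q$ gives reconstruction.\qed

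\section{Concluding remarks}

We have shown that clustering has a consequence for every polynomial-time algorithm, including those that use Gaussian elimination: a hard problem confined to a few variables cannot be evaded by giving up on those variables. For $r$-XORSAT, this difficulty appears within $n^{1-\delta}$ equations of the birth of the 2-core.

We conjecture that $\crec$ is also sharp for Theorem~\ref{tmain}. That is, for $c<\crec$ and every $\rho>0$, there should be a polynomial-time $(\eps n,\rho n)$-robust sampler for some $\eps>0$. It would suffice to have an approximate sampler for $\mu_G$, and to show that every measure with density $e^{O(\eps n)}$ relative to $\mu_G$ is close to $\mu_G$ in transportation distance.

Theorem~\ref{tmain} uses a stronger assumption than Theorem~\ref{txor}, and a larger adversary. A polynomial-time algorithm that recovers the fingerprint from a corrupted sample would remove the prover from our reduction. A quantitative version of Theorem~\ref{tfinger} might reduce the adversary to $n^\gamma$ constraints.

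Finally, random $r$-SAT does not satisfy (S1), so deleting clauses changes the local law of a typical solution. Extending Lemma~\ref{lhide} to that setting seems to need a new idea.

\end{document}
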